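# A short proof that planar distance oracles can be built in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mozes and Prigan proved that a weighted planar digraph can be preprocessed in $n^{1+o(1)}$ time and space so that exact distances can be reported in $\log^{2+o(1)}n$ time. We give a short proof of this theorem, including its whole space–query tradeoff. After the usual normalization of the input, we use only the planar separator theorem and FR-Dijkstra. No earlier distance oracle is assumed. The proof also improves the query time to $\log^{1+o(1)}n$.

## 1. Introduction

### Known results

Cabello [Cab19] introduced Voronoi diagrams as a tool for planar distances. Cohen-Addad, Dahlgaard and Wulff-Nilsen [CDW17] and Gawrychowski et al. [GMWW18] applied them to exact distance oracles. Charalampopoulos et al. [CGMW19] and Long and Pettie [LP21] then obtained oracles with

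$$\text{space } O(mk\,n^{1+1/m+1/k})\quad\text{and query time } O(2^m k\log^2 n\log\log n) \tag{1}$$

for parameters $m$ and $k$; see the joint journal version [CGL+23]. Their oracles of almost linear size took $n^{3/2+o(1)}$ time to build. For undirected graphs, Boneh et al. [BGM+25] achieved polylogarithmic query time after $\tilde O(n^{4/3})$ preprocessing. The best known result is the following.

**Theorem (Mozes and Prigan [MP26]).** *For every $m\in\omega(1)\cap o(\log n)$ and $k=O(\log n)$, an oracle with the bounds (1) can be built in $n^{1+o(1)}$ time. In particular, $n^{1+o(1)}$ preprocessing time and space suffice for query time $\log^{2+o(1)}n$.*

I know of no other proof. Theirs constructs the data structure of [CGL+23]. It reduces Voronoi diagrams to the case of three sites using [BGM+25], and finds trichromatic faces by mutually recursive searches on coarse primal and dual trees. It needs two decision rules, each with its own case analysis, and a separate construction for large $m$.

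### What is new

We build a different and simpler data structure, with better bounds.

**Theorem 1.** *Let $G$ be an $n$-vertex planar digraph with real lengths and no negative cycle, and let $1\le m,k\le\log_2 n$ be integers. An exact distance oracle for $G$ with*

$$\text{space } O(mk\,n^{1+1/m+1/k})\quad\text{and query time } O(2^m k\log n)$$

*can be built deterministically in time $n^{1+1/m+1/k}\cdot 2^{O(\sqrt{\log n}\log\log n)}$.*

This gives the Mozes–Prigan bounds for all their parameters. Given their $m$ and $k$, apply Theorem 1 with $m$ and $\lfloor\log_2 n\rfloor$. The construction time is $n^{1+o(1)}$, the query time is $O(2^m\log^2 n)$, and the space is $O(mn^{1+1/m}\log n)$. These satisfy (1), because $kn^{1/k}\ge\ln n$ for every $k$. Taking instead $m=k=\lceil\log\log\log n\rceil$ gives $n^{1+o(1)}$ preprocessing time and space with query time $\log^{1+o(1)}n$.

Point location in a planar Voronoi diagram repeatedly asks on which side of a fundamental cycle the target lies. We call this a *cover query*. The proof rests on three observations.

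1. Cut the Euler tour of a shortest path tree into intervals, one per Voronoi cell. Besides the ends of each interval, point location needs only their lowest common ancestor in the dual tree. A fundamental cycle encloses this ancestor exactly when it encloses both ends. So we can answer cover queries about this face before we know it, and can *find it by running point location on it* (Lemma 5).
2. If two trees agree along an interval, a cover query in one reduces to two cover queries in the other (Lemma 4). This carries the search through all levels of the recursion.
3. The stretch of a shortest path between its first entry into a region and its last exit is determined by two boundary vertices. Small tables therefore answer cover queries in $O(k)$ time (Lemma 9).

Several ideas come from earlier work. These are centroid point location [GMWW18], recursion through the outsides of regions [CGMW19], and halving the set of sites [GKM+21]. Keeping two candidates per level and recording first and last boundary vertices are from [LP21]. Searching one site's shortest path tree, refined level by level, is from [MP26]. Crossing parities are a standard device; see for example [MNNW18]. We use no lemma from these papers.

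## 2. Preliminaries

Lengths can be added, subtracted and compared in constant time. The notation $\tilde O$ hides a fixed power of $\log n$. A *dart* is an edge with a direction, and $\bar d$ is the reverse of the dart $d$.

We apply the standard $\tilde O(n)$-time reductions: reweighting [MW10], splitting vertices with zero-length edges, and adding vertices and very long darts. Then $G$ is a simple triangulation of the sphere with bounded degree, and every dart has nonnegative length. From now on $n$ is the number of faces, and $L=\lceil\log_2 n\rceil$.

Following [EFL18], replace each length $\ell(d)$ by the triple $(\ell(d),1,\alpha(d))$, ordered lexicographically. Here $\alpha(d)$ is the net flow across $d$ from left to right when every face sends one unit to a fixed face along a dual spanning tree. Two internally disjoint paths with the same ends differ in $\alpha$ by the number of faces they enclose. Hence lengths are positive and *shortest paths are unique in every subgraph*.

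A set $D$ of faces is *connected* if it is connected in the dual graph. We also write $D$ for the subgraph formed by these faces. The *holes* of a connected set are the connected components of its complement. A hole and its complement are both connected, so each hole is bounded by a simple cycle. The edges of these cycles are the *boundary edges* of $D$, and their vertices form $\partial D$. The other vertices of $D$ are *interior*.

### Regions and domains

The next lemma is a version of recursive $r$-division [Fre87, KMS13]. We prove it because we need regions that are connected in the dual. The spanning tree in the proof follows the idea of [Kol25].

**Lemma 2.** *In $\tilde O(n)$ time we can compute, for each level $j=0,\dots,L$, a partition of the faces into connected **regions** such that:*

- *the only region of level $L$ is $G$, and each region of level $j>0$ is the union of at most 10 regions of level $j-1$, its children;*
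- *each region of level $j$ has at most $2^j$ faces, $O(2^{j/2})$ boundary edges, and at most 18 holes;*
- *the regions of level $j$ have $B_j=O(n/2^{j/2})$ boundary edges in total.*

*Proof.* Every connected planar graph with $N$ nodes and maximum degree 3 has a spanning tree whose fundamental cuts have $O(\sqrt N)$ edges each. Indeed, by the separator theorem [LT79], we can find in linear time $O(\sqrt N)$ edges whose deletion leaves components of at most $2N/3$ nodes. Build trees in the components recursively and join them with deleted edges. A fundamental cut consists of deleted edges and at most one fundamental cut of a component, so the bounds sum geometrically. Choose $\kappa\ge1$ so that nine such cuts have at most $\kappa\sqrt N$ edges, and put $\beta=20\kappa$.

Build the levels from the top, allowing $\beta2^{j/2}$ boundary edges per region of level $j$. A region that already meets the bounds for level $j-1$ is its own only child. Otherwise, take the above spanning tree of its dual graph. Weight its faces in three ways: one unit per face, one unit per boundary edge, and one unit per hole. Units of the last two kinds are placed on an adjacent face. Choose a centroid node for each weighting and delete the at most nine tree edges at these nodes. The resulting components are the children.

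Each child is a single face, which meets all the bounds, or has at most half of each weight. In the latter case it has at most $2^{j-1}$ faces and at most $(\beta/2+\kappa)2^{j/2}\le\beta2^{(j-1)/2}$ boundary edges. Each of its holes contains a sibling, or is a hole of the parent whose unit lies in the child. So it has at most $9+9$ holes.

At most $n/2^{j-1}+B_j/(\beta2^{(j-1)/2})$ regions of level $j$ are split, and each adds at most $2\kappa2^{j/2}$ to the total boundary. Thus $B_{j-1}\le1.2\,B_j+O(n/2^{j/2})$. Since $1.2<\sqrt2$ and $B_L=0$, the last claim follows. ∎

A *domain* is a region $R$ of level less than $L$, or a hole of such a region. Domains arising in different ways are treated as distinct. Every domain is connected and has $O(1)$ holes, and a domain that is a hole has exactly one. By Lemma 2, $\sum_D|\partial D|^2=O(n\log n)$.

Each hole of $R$ is a union of siblings of $R$ and holes of its parent. We record these inclusions. Given a face outside $R$, we can then find the hole containing it in $O(\log n)$ time, by following inclusions down from the lowest ancestor of $R$ that contains the face.

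**Lemma 3.** *Let $1\le m\le L$. Every domain other than a region of level 0 can be partitioned into domains, its **parts**, so that every chain of successive parts has at most $m+1$ steps and*

$$\sum_D|\partial D|\,\sigma(D)=O(mn^{1+1/m}).$$

*Here, if $D$ is the region $R$ or a hole of $R$, then $\sigma(D)=|\partial R|+\sum_Y|\partial Y|$, summed over the parts $Y$ of $D$.*

*Proof.* Put $b=\lceil2L/m\rceil$, and mark level $L$ and all multiples of $b$. Let $R$ have level $j<L$.

If $j>0$, let $i$ be the highest marked level below $j$. The parts of $R$ are its descendants of level $i$. The regions of level $j$ contribute $O(2^{j/2})\cdot O(n/2^{i/2})$ to the sum.

For the holes of $R$, let $i$ be the lowest marked level above $j$, and let $R^+$ be the ancestor of $R$ of level $i$. The complement of $R$ is partitioned into the holes of $R^+$ and the siblings of the regions on the path from $R$ up to, but excluding, $R^+$. The parts of a hole of $R$ are those of these domains that it contains. There are $O(1)$ of them per level, so $\sigma=O(2^{i/2})$. The holes of level $j$ contribute $O(n/2^{j/2})\cdot O(2^{i/2})$.

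Both contributions are $O(n2^{|i-j|/2})$. Over a stretch between consecutive marked levels they sum to $O(n2^{b/2})=O(n^{1+1/m})$. There are at most $\lceil m/2\rceil$ stretches. A chain passes first through holes and then through regions, and each phase takes at most one step per stretch. ∎

The part containing a given face can again be found in $O(\log n)$ time. We need one more standard tool.

**FR-Dijkstra** ([FR06]; see [GK18] for several holes). *Let $K_D$ be the complete digraph on $\partial D$ with lengths $\operatorname{dist}_D$. Once computed, $K_D$ can be preprocessed in $\tilde O(|\partial D|^2)$ time if $D$ has one hole, and in $\tilde O(|D|+|\partial D|^2)$ time if it has $O(1)$ holes. A shortest path tree in a union $K_{D_1}\cup\dots\cup K_{D_q}$ can then be computed in $\tilde O(\sum_i|\partial D_i|)$ time.*

## 3. Searching a tree through its tour

This section does not involve lengths. Let $T$ be a rooted spanning tree of a triangulated sphere, with a chosen *first dart* leaving the root. Write $\operatorname{next}(d)$ for the dart after $d$ counterclockwise around its tail, and $f(d)$ for the face to the right of $d$.

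The *tour* of $T$ walks around the tree and lists every dart once (see [Ber07]). It starts at the first dart. The successor of $d$ is $\operatorname{next}(\bar d)$ if $d$ belongs to a tree edge, and $\operatorname{next}(d)$ otherwise. Write $\prec$ for this order. The *span* of an edge with darts $a\prec\bar a$ is the interval $(a,\bar a]$. We use the standard properties of this walk.

- **Tree edges.** The dart $a$ points away from the root. The span consists of the darts whose tails lie below the edge in $T$.
- **Non-tree edges.** These form a dual spanning tree $T^*$ of maximum degree 3, which we root at the face of the first dart. The faces $f(d)$ trace an Euler tour of $T^*$. The span of an edge consists of the darts $d$ with $f(d)$ below that edge in $T^*$. Equivalently, its fundamental cycle separates $f(d)$ from the root face.

A non-tree edge *covers* the darts in its span. Thus it covers $\theta$ exactly when one of its two darts precedes $\theta$ and the other does not. A *cover query about $\theta$* asks whether a given non-tree edge covers $\theta$.

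Our trees are too large to store. We access them through two operations.

- **Path**$(v)$ returns the path from the root to $v$ as a *rope*, that is, a persistent balanced binary tree with darts at its leaves. Ropes support concatenation, extraction of subpaths, indexing and total length in $O(\log n)$ time.
- **Find** may ask cover queries about a hidden dart $\theta$. It returns a list of darts that includes $\theta$.

A tree has *cost* $c$ if Path takes time at most $c$, and Find takes time at most $c^2$ and asks at most $c$ queries. These bounds must hold whatever answers Find receives.

Two calls to Path and polylogarithmic time suffice to compare two darts. Append each dart to the root path of its tail and find the longest common prefix by binary search. If one sequence is a prefix of the other, it comes first. Otherwise the order around the branching vertex decides. Path also tells us whether an edge is in $T$, so we can step along the tour in either direction.

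Let $T$ and $T'$ be such trees, in possibly different triangulations that share some edges. They *agree* at a vertex if both of the following hold:

- it has the same darts in the same cyclic order in both triangulations;
- it has the same parent edge in both trees, or is the root of both with the same first dart.

An interval $I$ of the tour of $T$ is *borrowed from $T'$* if the trees agree at the tail of every dart of $I$.

**Lemma 4 (transfer).** *Let $I$ be borrowed from $T'$, and let $\theta\in I$ be hidden. A cover query about $\theta$ in $T'$ can be answered with at most two cover queries about $\theta$ in $T$, $O(\log n)$ calls to Path in the two trees, and polylogarithmic time.*

*Proof.* Consider consecutive darts $a,a^+$ of $I$. If $a$ is a tree dart of $T$, the trees agree at both its ends. So it is also a tree dart of $T'$, with the same successor. If $a$ is a tree dart of neither tree, its successor is $\operatorname{next}(a)$ in both. If $a$ is a tree dart of $T'$ only, it leads to a child, since the trees agree at its tail. The tour of $T'$ then lists the span $(a,\bar a]$ and continues with $\operatorname{next}(a)=a^+$. Call such a span a *gap*.

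Thus inserting the gaps into $I$ gives an interval $I'$ of the tour of $T'$. In particular, both tours order $I$ in the same way. Membership in $I$ and $I'$ can be tested by comparisons.

Call $a\in I$ an *exit* if it is a non-tree dart of $T$ and $\bar a\notin I$. For an exit, one query in $T$ decides whether $a$ precedes $\theta$. Indeed, comparing $\bar a$ with the ends of $I$ tells us whether $\bar a$ precedes $\theta$ in $T$, and the query tells us whether exactly one of $a,\bar a$ does.

Now let $e$ be a non-tree edge of $T'$. If both its darts lie in $I$, then $e$ is a non-tree edge of $T$, and we ask the same query there. Otherwise we decide, for each dart $d$ of $e$, whether $d$ precedes $\theta$ in $T'$.

- If $d\notin I'$, compare it with the ends of $I'$.
- If $d\in I$, it is either the last dart of $I$, which does not precede $\theta$, or an exit.
- If $d$ lies in a gap $(a,\bar a]$, then $a$ is an exit, and $d$ precedes $\theta$ exactly when $a$ does. The root path in $T'$ to the tail of $d$ contains $a$. Its darts that lie in gaps are exactly those after $a$, so binary search finds $a$. ∎

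An *index* for a partition of the tour into $p$ intervals is a binary decision tree of cover queries, of size $O(p)$ and depth $O(\log n)$. The leaf reached by a dart $\theta$ names one of the following:

- at most two intervals, one of which contains $\theta$; or
- the face $f(\theta)$, together with the interval of each of its three darts.

So an index narrows a hidden dart down to three intervals, and a known dart down to two.

**Lemma 5 (indexing).** *Suppose Path on $T$ takes time at most $c$. Suppose the tour is partitioned into $p$ given intervals, each a single dart or borrowed from a given tree of cost $c$. Then an index can be built in $\tilde O(pc^3)$ time, after which $T$ has cost $\tilde O(c)$.*

*Proof.* Let an interval $I$ have first dart $a$ and last dart $b$. Its *top* is the lowest common ancestor (LCA) of $f(a)$ and $f(b)$ in $T^*$.

*Finding the tops.* This is trivial for a single dart, so let $I$ be borrowed from $T'$. A walk in $T^*$ from $f(a)$ to $f(b)$ passes through their LCA. Hence the top is $f(\theta)$ for some $\theta\in I$, and

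$$\text{an edge covers }\theta\iff\text{it covers both }a\text{ and }b.$$

We can therefore answer cover queries about $\theta$ in $T$ by comparisons. By Lemma 4 we can answer them in $T'$, so we run Find on $T'$. A listed dart $d\in I$ satisfies $f(d)=f(\theta)$ exactly when each non-tree edge of $f(d)$ covers both or neither of $d$ and $\theta$. Testing this identifies the top, in $\tilde O(c^3)$ time overall.

*Building the index.* List the faces of the first and last darts of all intervals in tour order. Let $J$ consist of these faces and the tops. Then $|J|\le3p$, and $J$ contains the root face.

The set $J$ is closed under LCAs. Indeed, the LCA of two consecutive list entries is in $J$: either it is a top, or the entries are equal or adjacent in $T^*$. For nodes listed along an Euler tour, the LCA of any two or more entries is the LCA of some two consecutive entries.

Delete the $O(p)$ edges of $T^*$ incident with $J$, and call the components *clusters*. Each face of $J$ is a cluster. Any other cluster has one deleted edge above it. It has at most one below it, since otherwise it would contain the LCA of two faces of $J$. Its darts therefore form a span with at most one smaller span removed, that is, at most two runs of the tour. Neither run contains the first dart of an interval, so each lies within one interval.

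Contracting the clusters gives a tree with $O(p)$ nodes and maximum degree 3. To compute it, sort the darts of the deleted edges together with the ends of the intervals. The nesting of the spans gives the tree, and the sorted order gives the interval of each run. The darts of the faces in $J$ are placed by binary search.

A cover query tells us on which side of a deleted edge the target face lies. Any tree of maximum degree 3 with at least two nodes has an edge with at most $3/4$ of the nodes on either side. Choosing such edges recursively gives the index.

*Implementing Find on $T$.* Follow the index to obtain at most three intervals. For a single dart, output it. For a borrowed interval, run Find on the tree it is borrowed from, answer its queries as in Lemma 4, and output its list. The run for the interval containing the hidden dart lists that dart. The other runs may receive meaningless answers, but obey the same bounds. In total we ask $O(\log n)+6c$ queries and spend $\tilde O(c^2)$ time. ∎

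## 4. Implicit shortest path trees

Complete each domain $D$ to a triangulated sphere $\hat D$ by replacing each hole with a new vertex, its *apex*, joined to the cycle bounding the hole. Fix a first dart at each apex. Edges at apexes count as having length zero.

A *site* of $D$ is a vertex of $\partial D$ together with a hole on whose cycle it lies. Let $A$ be a nonempty set of sites on one hole, with weights $\omega$, and let $z$ be the apex of that hole. Define a spanning tree $T_A$ of $\hat D$, rooted at $z$, as follows.

- The root path to $v\in D$ is the dart $zs$ followed by the shortest $s$–$v$ path in $D$. Here $s\in A$ minimizes $\omega(s)+\operatorname{dist}_D(s,v)$, with ties broken by a fixed order of the sites. We say that $s$ *wins* at $v$.
- Every other apex hangs as a leaf from a fixed neighbour.

This is a tree, because a site that wins at $v$ also wins all along its path to $v$. The subtrees below $z$ are the Voronoi cells. For $A=\{s\}$ we write $T_{D,s}$. The domain $D$ is *ready with cost $c$* if all trees $T_{D,s}$ have cost $c$ and $K_D$ has been preprocessed for FR-Dijkstra.

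**Lemma 6 (many sites).** *If $D$ is ready with cost $c$, then after $\tilde O(|A|c^3)$ preprocessing, Path on $T_A$ takes $\tilde O(c)$ time.*

*Proof.* If $|A|\le2$, call Path for each site and return the winner's path. Otherwise preprocess the two halves of $A$ recursively. Taking the better of their answers gives a temporary implementation of Path on $T_A$.

Use it to find the tree darts $zs$, and cut the tour just before each of them except the first. In the interval containing $zs$, every tail is $z$ or lies in the subtree of $s$. So this interval is borrowed from $T_{D,s}$. Build an index by Lemma 5. With each edge $xy$ queried by the index, store the sites $s,t$ on the root paths of $x,y$. If an end is $z$, use any site for it.

The tree $T_{\{s,t\}}$ has the same root paths to $x$ and $y$ as $T_A$, and the same root face. So $xy$ has the same fundamental cycle, and covers the same darts, in both trees. A cover query about a known dart can therefore be answered by two comparisons in $T_{\{s,t\}}$, in $\tilde O(c)$ time.

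To answer Path$(v)$, run the index on a dart leaving $v$. This leaves at most two sites, including the winner at $v$, and we return the better of their paths. This implementation no longer calls the two halves, so its running time does not grow along the recursion. Each of the $O(\log n)$ recursion depths takes $\tilde O(|A|c^3)$ preprocessing time. ∎

(A trichromatic face has its darts in three different intervals, so it belongs to the set $J$ of Lemma 5. We have thus also computed all Voronoi vertices, which is the main task in [MP26].)

Next let $X$ be a domain or $G$ itself, with $\hat G=G$. Suppose $X$ is partitioned into domains $Y_1,\dots,Y_q$, and that the one containing a given face can be found in $O(\log n)$ time. Put $\sigma=\sum_i|\partial Y_i|$. Call the vertices of $\bigcup_i\partial Y_i$ and the apexes of $\hat X$ *special*. All vertices of $\partial X$ are special, and each nonspecial vertex is interior to exactly one $Y_i$.

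Let $T$ be the tree $T_{X,u}$ for a site $u$. If $X=G$, let it instead be the shortest path tree from a special vertex $u$, with any first dart.

**Lemma 7 (assembly).** *Suppose all $Y_i$ are ready with cost $c$. In $\tilde O(\sigma c^3)$ time we can implement $T$ with cost $\tilde O(c)$ and build an index with $O(\sigma)$ intervals. Each interval is labelled by a vertex $s$ and is of one of two kinds:*

1. *it is a single dart whose tail $s$ is special; or*
2. *its tails are interior to one $Y_i$ and are descendants of $s\in\partial Y_i$ in $T$.*

*Proof.* A path in $X$ between special vertices splits into paths that each join two boundary vertices within one $Y_i$. So FR-Dijkstra on $\bigcup_iK_{Y_i}$ computes $\operatorname{dist}_X(u,s)$ for all special vertices $s$ of $X$. Expand each edge of its shortest path tree by a call to Path in the relevant $Y_i$, dropping the initial apex dart. Concatenating these ropes from the root down gives the root path of every special vertex. An apex needs at most one extra dart.

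If $v$ is interior to $Y=Y_i$, then

$$\operatorname{dist}_X(u,v)=\min_{s\in\partial Y}\bigl(\operatorname{dist}_X(u,s)+\operatorname{dist}_Y(s,v)\bigr).\tag{2}$$

Apply Lemma 6 to every hole of every $Y_i$, with all its sites and the weights $\omega(s)=\operatorname{dist}_X(u,s)$. To answer Path$(v)$, query the $O(1)$ holes of $Y$ to obtain a minimizer $s$ of (2). Append its path in $Y$ to the stored root path of $s$. By uniqueness of shortest paths, the result is the root path of $v$. This takes $\tilde O(c)$ time.

Sort the $O(\sigma)$ darts with special tails and make each an interval. The nonempty runs of the remaining darts are the other intervals. Consecutive darts of a tour have equal tails or tails joined by a tree edge. So the tails in a run lie in one component $C$ of the forest obtained from $T$ by deleting the special vertices. All of $C$ is interior to one $Y=Y_i$.

Take one tail $v$ of the run, and label the run by the minimizer $s$ of (2) found for $v$. The tree path from $s$ to $v$ lies in $Y$ and passes through the highest vertex of $C$. Hence, for every $w\in C$, the tree path from $s$ to $w$ lies in $Y$. It is shortest in $X$, so it is shortest in $Y$. Thus $T$ and $T_{Y,s}$ agree at $w$, and the run is borrowed from $T_{Y,s}$. Now apply Lemma 5. ∎

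**Proposition 8.** *All domains can be made ready with cost $\lambda=2^{O(\sqrt{\log n}\log\log n)}$, in total time $n\lambda^{O(1)}$.*

*Proof.* Apply Lemma 3 with $m_0=\lceil\sqrt L\rceil$, and process each domain after its parts. For a region of level 0, the triangulation $\hat D$ has constant size and Find lists all darts. For any other domain, apply Lemma 7 to each of its $O(|\partial D|)$ sites. In either case, then compute $K_D$ by calls to Path and preprocess it.

Each of the at most $m_0+1$ steps of a chain multiplies the cost by a fixed power of $\log n$, which gives the bound $\lambda$. By Lemma 3, the applications of Lemma 7 take $\tilde O(n^{1+1/m_0}\lambda^3)$ time in total. The graphs $K_D$ take $\tilde O(n\lambda)$ time, because only regions can have several holes and their total size is $O(n\log n)$. ∎

## 5. Fast cover queries

Keep only the levels of the hierarchy that equal $L$ or are multiples of $h=\lceil L/(4k)\rceil$. In this section, regions and children refer to this coarser hierarchy. It has $O(k)$ levels, and each region has at most $10^h=O(n^{1/k})$ children.

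Choose a face $f_R$ in every region $R$. For each child $Q$ of $R$, choose a dual path $\gamma_Q$ inside $R$ from $f_R$ to $f_Q$. Concatenating these paths along the ancestors of a face $f$ gives a dual walk $\gamma_f$ from $f_G$ to $f$. For a path $\pi$ in $G$, let $\chi(\pi,f)$ be the parity of the number of crossings of $\pi$ with $\gamma_f$.

**Lemma 9.** *Suppose we are given $N$ paths, each a shortest path of $G$ or a single dart, as ropes with $M$ distinct nodes in total. In $\tilde O((n+N+M)n^{1/k})$ time we can build a structure of size $O(k(n+N)n^{1/k})$ that returns $\chi(\pi,f)$, for any of these paths and any face, in $O(k)$ time.*

*Proof.* An edge is *inner* to $R$ if both its faces lie in $R$. Let $\pi|R$ be the subpath of $\pi$ from its first to its last inner edge of $R$. It is empty if there is no such edge, and it may leave $R$ in between. For a child $Q$ of $R$ we have $(\pi|R)|Q=\pi|Q$. Moreover, all crossings of $\pi$ with $\gamma_Q$ lie on $\pi|R$.

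For each nonempty $\pi|R$ keep a *record* $(R,\pi|R)$. For each child $Q$, it holds the parity of the crossings with $\gamma_Q$ and a pointer to the record $(Q,\pi|Q)$. The pointer is null if $\pi|Q$ is empty. To compute $\chi(\pi,f)$, start at $(G,\pi)$ and descend towards $f$, adding the bits until a null pointer is reached. Each face stores the $O(k)$ child numbers needed for this descent.

Equal records are stored once. By uniqueness of shortest paths, a record is determined by its *key*, which consists of $R$ and the first and last darts of $\pi|R$.

*Size.* There are $O(|\partial R|^2)$ keys for which both endpoints of $\pi|R$ lie in $\partial R$. By Lemma 2, this is $O(n)$ per level. If $\pi|R$ starts at an interior vertex of $R$, then it starts with the first dart of $\pi$, because all edges at that vertex are inner. The same holds at the other end. An edge is inner to at most one region per level, so each path contributes at most two further records per level. Thus there are $O(k(n+N))$ records, each of size $O(n^{1/k})$.

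*Construction.* Each rope node represents a shortest path or a single dart. We build the records of all these paths bottom-up, keeping the keys in a balanced search tree. The records of a single dart are read off from the paths $\gamma_Q$, whose total length is $O(kn^{1+1/k})$.

For a concatenation $\pi=\pi_1\pi_2$, we merge the records of $\pi_1$ and $\pi_2$ at $R$, starting with $R=G$. If one is null, return the other. Otherwise the key of $\pi|R$ has the first dart of $\pi_1|R$ and the last dart of $\pi_2|R$. If this key is present, return its record. If not, create the record by adding the bits modulo 2 and merging recursively at each child.

Only a call that creates a record recurses. By the count above, $O(k(n+M))$ records are created, which gives the time bound. Finally, discard the records not reachable from the $N$ given paths. ∎

Let $T_u$ be the shortest path tree of $G$ from $u$, with root face $f_0$. The fundamental cycle of an edge $xy$ is the sum modulo 2 of three paths: the dart $xy$ and the shortest paths from $u$ to $x$ and to $y$. A cycle separates two faces exactly when it crosses a dual walk between them an odd number of times. Summing over these three paths $\pi$, we get

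$$xy\text{ covers }\theta\iff\sum_\pi\bigl(\chi(\pi,f(\theta))+\chi(\pi,f_0)\bigr)\text{ is odd}.\tag{3}$$

## 6. Proof of Theorem 1

**Construction.** Make all domains ready by Proposition 8. Then apply Lemma 3 again, now with the parameter $m$ of the theorem. From here on, "parts" refers to this second application.

Let $D$ be a domain that has parts. It is a region $R$ or a hole of $R$. Partition $G$ into $R$ and its holes, and replace $D$ by its parts. This partition has total boundary size $O(\sigma(D))$. For each $u\in\partial D$, apply Lemma 7 to it with $X=G$. Keep the resulting index, called the index of $(D,u)$. With each label $s$, store $\operatorname{dist}_G(u,s)$.

By Lemma 3, these indexes have total size $O(mn^{1+1/m})$ and take $n^{1+1/m}\lambda^{O(1)}$ time to build. For each edge that they query, obtain ropes for the three paths in (3) by calls to Path. Apply Lemma 9 to all these paths together. Here $N=O(mn^{1+1/m})$, and $M$ is at most the time spent so far. Then discard the ropes and the implicit trees.

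The total time is $n^{1+1/m+1/k}\lambda^{O(1)}$, and the remaining space is $O(mk\,n^{1+1/m+1/k})$. By (3), any stored index can now be run on a known dart in $O(k\log n)$ time.

**Query.** Given $u$ and $v$, choose a dart $\theta$ leaving $v$ and a face $g\ne f(\theta)$ incident with $u$. Let $D_0$ be the hole of the level-0 region $\{g\}$. Then $u\in\partial D_0$ and $f(\theta)\in D_0$. Let $D_{i+1}$ be the part of $D_i$ containing $f(\theta)$. This chain ends at a level-0 region $D_t$, with $1\le t\le m+1$.

Return $\mathrm{Dist}(0,u)$, where $\mathrm{Dist}(i,s)$ is defined as follows.

1. If $s=v$, return $0$.
2. If $i=t$ or $s\notin\partial D_i$, return $\infty$.
3. Run the index of $(D_i,s)$ on $\theta$, obtaining at most two intervals. Return the minimum of $\operatorname{dist}_G(s,s')+\mathrm{Dist}(i+1,s')$ over their labels $s'$.

**Correctness.** Every finite value of $\mathrm{Dist}(i,s)$ is the length of a walk from $s$ to $v$. We show by downward induction on $i$ that it equals $\operatorname{dist}_G(s,v)$ whenever $i<t$ and $s\in\partial D_i$.

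One of the intervals in step 3 contains $\theta$. If $v$ is special for this index, the label of that interval is $v$, and we are done. Otherwise $v$ is interior to the domain of the partition that contains $f(\theta)$, which is $D_{i+1}$. A single face has no interior vertex, so $i+1<t$. By Lemma 7, the label $s'$ lies on $\partial D_{i+1}$ and on the shortest path from $s$ to $v$. The claim follows by induction.

**Query time.** Finding the chain takes $O(m\log n)$ time. There are $O(2^m)$ calls to $\mathrm{Dist}$. Each looks up its index by binary search in $\partial D_i$ and runs it in $O(k\log n)$ time. The total is $O(2^mk\log n)$. ∎
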